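\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem*{Mainprime}{Theorem A$'$}
\newtheorem*{thmcl}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{question}{Question}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
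\newtheorem{defin}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[No Herman rings for strongly dissipative H\'enon maps]
{Non-existence of Herman rings for strongly dissipative H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polynomial in one variable has no Herman ring, by the maximum principle.
Krikorian showed that the quadratic H\'enon map $(x,y)\mapsto(x^2+c-by,x)$ can have an
attracting Herman ring when $|b|$ is slightly less than $1$, and asked whether this
persists under stronger dissipation. We prove that there is an absolute constant $b_0>0$
such that, for $0<|b|<b_0$ and every $c\in\C$, this map has no Herman ring of any period,
modulus or rotation number. The same holds in every degree for polynomials with bounded
coefficients. The periodic Fatou components of these maps are therefore of the same three
types as those of polynomials. The proof rests on a substitute for the maximum principle,
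which also shows that the filled Julia set has trivial first \v Cech cohomology.
No hyperbolicity or genericity is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{H\'enon maps, Fatou components and Herman rings}

\subsection{H\'enon maps}
Let $p$ be a monic polynomial of degree $d\ge2$ and let $b\in\C^*$. The H\'enon map
\[
f=f_{p,b}:\C^2\ni(x,y)\mapsto(p(x)-by,\,x)\in\C^2
\]
is a polynomial automorphism with Jacobian $b$. It is called \emph{dissipative} if
$|b|<1$ and \emph{moderately dissipative} if $|b|<d^{-2}$. When $b\to0$ it degenerates to
the polynomial $p$.

Let $K^+$ (resp.\ $K^-$) be the set of points with bounded forward (resp.\ backward)
orbit. The compact set $K=K^+\cap K^-$ is the \emph{filled Julia set}. The Fatou
components with bounded orbits are the connected components of $\inte K^+$.

\subsection{Periodic Fatou components}
The following classification is due to Bedford and Smillie \cite{BS2} for recurrent
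components and to Lyubich and Peters \cite{LP1} for non-recurrent ones.

\begin{thmcl}
Let $f$ be moderately dissipative and let $\Omega$ be a component of $\inte K^+$ with
$f^N(\Omega)=\Omega$. Then one of the following holds.
\begin{enumerate}
\item $\Omega$ is the basin of an attracting fixed point of $f^N$.
\item There are a closed submanifold $\cA\subset\Omega$, biholomorphic to a disk or to an
annulus, and a holomorphic retraction $\pi:\Omega\to\cA$. The map $f^N$ acts on $\cA$ as
an irrational rotation, and its orbits in $\Omega$ converge to $\cA$.
\item The orbits of $f^N$ in $\Omega$ converge to a semi-parabolic fixed point in
$\partial\Omega$.
\end{enumerate}
\end{thmcl}

Cases (1) and (2) describe the recurrent components of every dissipative H\'enon map.

\begin{defin}
In case (2), $\cA$ is a \emph{Siegel disk} if it is a disk and a \emph{Herman ring} if it
is an annulus.
\end{defin}

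\subsection{Herman rings}
Attracting, parabolic and Siegel basins all have counterparts for polynomials in one
variable. Herman rings do not: the hole of the ring would have bounded orbits, by the
maximum principle. Whether H\'enon maps can have Herman rings remained open from
\cite{BS2} until Krikorian \cite{Kr} constructed examples in the quadratic family. His
examples have $|b|$ close to $1$, and he asked the following (\cite[Question 4]{Kr}).

\begin{question}\label{q}
Does some moderately dissipative H\'enon map have a Herman ring?
\end{question}

To our knowledge, Herman rings had been ruled out only under additional hypotheses of
hyperbolic type. This covers hyperbolic maps \cite{BS1}, in particular small perturbations
of hyperbolic polynomials \cite{FS,HO}, and moderately dissipative maps with a dominated
splitting on the Julia set \cite{LP2}.

A small Jacobian is not an obstruction by itself. Yampolsky \cite{Ya} (see also \cite{GY})
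obtained attracting Herman rings for strongly dissipative perturbations of one-dimensional
annulus maps. Nor does every theorem on polynomials pass to dissipative H\'enon maps, as
the wandering Fatou components of Berger and Biebler \cite{BB} show.

\section{Results}

\subsection{Non-existence of Herman rings}

\begin{Main}[No Herman rings]\label{A}
For every $d\ge2$ and $A>0$ there exists $b_0=b_0(d,A)>0$ with the following property. If
$p$ is monic of degree $d$, its coefficients have modulus at most $A$, and $0<|b|<b_0$,
then $f_{p,b}$ has no Herman ring.
\end{Main}

The constant $b_0$ does not depend on the period, the modulus or the rotation number of
the ring. In degree $2$ no bound on the coefficients is needed.

\begin{Mainprime}[The quadratic family]
There exists $b_0>0$ such that, for all $c\in\C$ and $0<|b|<b_0$, the map
$(x,y)\mapsto(x^2+c-by,x)$ has no Herman ring.
\end{Mainprime}

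With \cite{Kr}, this shows that the quadratic family has two regimes: Herman rings occur
under weak dissipation and disappear under strong dissipation. Taking $b_0\le d^{-2}$ and
using the classification above, we obtain the exact analogue of the classification for
polynomials.

\begin{Cor}
For the maps of Theorems \ref{A} and A$'$, every periodic component of $\inte K^+$ is an
attracting basin, a semi-parabolic basin or the basin of a Siegel disk. In particular its
closure contains a periodic point.
\end{Cor}

\subsection{Loops in the filled Julia set}
The filled Julia set of a polynomial does not separate the plane, or equivalently its
first \v Cech cohomology vanishes. This property survives in dimension two.

\begin{Main}[The filled Julia set has no loops]\label{B}
Under the hypotheses of Theorem \ref{A}, $\check H^1(K;\Z)=0$. That is, every continuous
function $K\to\C^*$ has a continuous logarithm.
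\end{Main}

Both theorems come from a quantitative statement on fillings of loops,
Theorem \ref{loop}.

\subsection{What remains open}
We answer Question \ref{q} negatively only for small Jacobians. Our constant $b_0$ is not
explicit, and the question stays open for $b_0\le|b|<d^{-2}$. For $d\ge3$ we do not know
whether $b_0$ can be taken independent of $A$.

\section{Sketch of the proof}

\subsection{The difficulty}
A loop in $K^+$ bounds a surface, but in general not a holomorphic one. If a vertical
stable foliation were available, we could project the surface to a horizontal line and
apply the maximum principle there. This foliation breaks down whenever an orbit passes
near a critical point of $p$. We have no control on these passages.

\subsection{A discounted distance}
Let $\delta$ be the distance to $K^+$, and set
\[
h=\inf_{l\ge0}\Lambda^l\,\delta\circ f^l
\]
for a large constant $\Lambda$. Where $h$ is comparable to $\delta$, the future orbit is
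not strongly contracted, and we find a vertical tube of width $\asymp\delta$ that avoids
$K^+$. Where $h<\delta$, one step of the dynamics divides $h$ by $\Lambda$. The key
fact is that $h$ satisfies a Harnack inequality on holomorphic disks avoiding $K^+$, with a
constant independent of $\Lambda$ (Section \ref{sec:h}).

The selection of good times is in the spirit of the Pliss lemma, as used by Crovisier and
Pujals \cite{CP}. The tubes are made of stable curves of finite order, a device of
Benedicks and Carleson \cite{BC}.

\subsection{Flattening}
We push a filling of the loop forward by $f$, collapse it along the tubes onto the line
$\{y=0\}$, and repeat (Sections \ref{sec:flat} and \ref{sec:loop}). In the collapsed region
the filling is a planar domain with integer multiplicities, and sheets of opposite
orientation cancel.

\subsection{A weighted maximum principle}
The Green function $G$ is harmonic on the planar domain. A weighted estimate in the manner
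of Agmon \cite{Ag} shows that $G$, weighted by a small power of $h$, is much smaller on the
part where $h\asymp\delta$ than on the whole domain. Conversely, each point of the domain
descends from such a part at an earlier time, with a gain of a power of $\Lambda$ for each
step skipped. The two inequalities force $G$ to decay exponentially on the fillings.

\subsection{From fillings to periods}
An invariant circle therefore links no vertical curve outside $K^+$. Volume contraction
then shows that all polynomial $1$-forms have zero integral on it; this is the moment
condition familiar from Wermer's work \cite{We}. For the core of a Herman ring this
contradicts the Oka--Weil theorem (Section \ref{sec:herman}).

\section{Notations and preliminaries}

\subsection{Constants}
Fix $d$ and $A$. A constant is \emph{universal} if it depends only on $d$ and $A$. The
letters $C,c$ denote positive universal constants that may change from line to line, and
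$X\asymp Y$ means $cX\le Y\le CX$.

We use three large parameters $H,\Lambda,B$. They receive universal values in
Subsections \ref{sec:tubes} and \ref{sec:end}, and no constant depends on a parameter that
has not yet been fixed. \emph{Throughout, $\beta:=|b|$ is assumed small in terms of
$d,A,H,\Lambda,B$.}

We give $\C^2$ the sup norm and write $\D$ for the unit disk. For $P=(x,y)$ we write
$f^n(P)=(x_n,x_{n-1})$.

\subsection{The Green function}
The function $G=\lim d^{-n}\log^+\|f^n\|$ is continuous and plurisubharmonic. It vanishes
exactly on $K^+$, is pluriharmonic elsewhere, and satisfies $G\circ f=dG$ (see \cite{BS1}).

Choose a universal $R\ge3$ such that $|p(x)|\ge4|x|$ and
$\frac12|x|^d\le|p(x)|\le2|x|^d$ for $|x|\ge R-2$. Choose a universal $M\ge2$ with
$1+|p'|\le M$ and $|p''|\le M$ on $\{|x|\le R\}$. For $H\ge16R$ put
\begin{gather*}
V=\{|x|\le R,\ |y|\le R\},\qquad S=\{|y|\le R\},\qquad \LL=\{y=0\},\\
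\cD=\{|y|<\max(H,|x|)\},\qquad U=\cD\setminus K^+ .
\end{gather*}
At a point within distance $1$ of $\cD$, and along its forward orbit, we have
$|by|\le\max(1,|x|)$. At such points
\begin{equation}\label{escape}
|x|\ge R-2\ \Longrightarrow\ |x_1-p(x)|\le\tfrac14|p(x)|\ \text{ and }\ |x_1|\ge3|x| .
\end{equation}
Hence $f(\cD)\subset\cD$ and $f(U)\subset U$, and the points of $K^+$ within distance $1$
of $\cD$ satisfy $|x|<R-2$. On $\cD$ we have
\begin{equation}\label{Gx}
\bigl|G-\log^+|x|\bigr|\le C,\qquad\text{and}\qquad G\ge c\ \text{ if }\ |x|\ge R-2 .
\end{equation}
Also $K\subset\{|x|,|y|<R-2\}$.

\subsection{Distances to $K^+$}
Let $K_y=\{x:(x,y)\in K^+\}$. For $P=(x,y)\in\cD$ set
\[
\delta(P)=\min\bigl(1,\dist(P,K^+)\bigr),\qquad \rho(P)=\dist(x,K_y).
\]
Then $\delta\le\rho$, and $\delta(P)<1$ implies $|x|<R-1$. Since $\|Df\|\le M$ on
$\{|x|\le R\}$, we get on $\cD$
\begin{equation}\label{holder}
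\delta\circ f\le M\delta,\qquad\text{and}\qquad G\le C\delta^\kappa\ \text{ where }\ \delta<1,
\end{equation}
with $\kappa=\log d/\log M$. For the second inequality, take the largest $n$ with
$M^n\delta<1$. Then $|x_n|<R$, so $G\le Cd^{-n}$.

\subsection{Uniform perfectness and Hardy's inequality}

\begin{lemma}\label{up}
There is a universal $c_0>0$ such that, for $|y|<H$, $e\in K_y$ and $0<r\le3R$, the set
$K_y$ meets the annulus $\{c_0r\le|x-e|\le r\}$.
\end{lemma}

\begin{proof}
Suppose that $K_y$ misses $\{\eta r\le|x-e|\le r\}$, with $\eta<1/4$. Let $\Gamma$ be the
circle $|x-e|=r/2$ in the line of height $y$. Let $t>0$ be the minimum of $G$ on $\Gamma$,
and let $\nu$ be the mass of $\frac1{2\pi}\Delta G$ inside $\Gamma$. Since $G(e,y)=0$,
Jensen's formula and Harnack's inequality give $\nu>0$ and
\[
\nu\log(1/2\eta)\le Ct .
\]
By \eqref{Gx}, $t\le C$, and there is a universal $T$ such that $G\ge T$ implies $|x|\ge R$
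on $\cD$. Let $n\ge0$ be least with $d^nt\ge T$, so that $d^nt\le C$. For $m\ge n$,
\eqref{escape} shows that the winding number of $x_{m+1}$ along $\Gamma$ is $d$ times that
of $x_m$. As $d^{-m}\log|x_m|\to G$ uniformly near $\Gamma$, the number $d^n\nu$ is the
winding number of $x_n$. It is thus a positive integer, so $\nu\ge d^{-n}\ge t/C$.
Therefore $\log(1/2\eta)\le C$.
\end{proof}

Ancona \cite{An} proved that Hardy's inequality
$\int\phi^2\dist(\cdot,\partial W)^{-2}\le C\int|\nabla\phi|^2$ holds for compactly
supported $\phi$ in any plane domain $W$ whose complement has uniform capacity density. By
Pommerenke \cite{Po}, this density condition is equivalent to uniform perfectness. The
constants involved depend only on one another. Applying this to
$W=\{|x|<2R\}\setminus K_0\subset\LL$, we get
\begin{equation}\label{hardy}
\int_\LL\phi^2\rho^{-2}\le C\int_\LL|\nabla\phi|^2
\end{equation}
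for every Lipschitz function $\phi$ with compact support in $W$. Integrals on $\LL$ are
taken with respect to area.

The function $G$ is nonnegative, subharmonic and bounded by $C$ on $\LL\cap\{|x|<2R\}$. Its
Dirichlet integral over $\{|x|\le3R/2\}$ is therefore at most $C$. Applying \eqref{hardy}
to a cutoff times $(G-s)_+$ and letting $s\to0$ gives
\begin{equation}\label{finite}
\int_{\LL\cap U\cap\{|x|\le R\}}G^2\rho^{-2}\le C .
\end{equation}

\section{A discounted distance and its Harnack inequality}\label{sec:h}

In this section we introduce the function $h$, prove its Harnack inequality, and construct
the vertical tubes.

\subsection{Definition and stable curves}
On $\cD$ define
\[
h=\inf_{l\ge0}\Lambda^l\,\delta\circ f^l .
\]
On $U$ we have $\delta\circ f^l=1$ for large $l$, locally uniformly. So the infimum is
attained there, and $h$ is positive and continuous on $U$. From \eqref{holder},
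\begin{equation}\label{hprop}
h=\min(\delta,\Lambda\,h\circ f),\qquad h\circ f\le Mh,\qquad
G\le Ch^\kappa\ \text{ where }\ h<1 .
\end{equation}
The next statement is proved in Appendix \ref{app}.

\begin{prop}[Stable curves of finite order]\label{curves}
Let $P=(x_0,y_0)\in U$ with $|y_0|<H$, and assume that $\rho:=\rho(P)\le6RB\,h(P)$. There
is a holomorphic function $g(\tau,y)$, defined for $|\tau|<4\rho$ and $|y|<H$, such that
\[
g(0,y_0)=x_0,\qquad|\partial_\tau g-1|\le\tfrac1{10},\qquad|\partial_yg|\le\tfrac1{2H},
\]
and with the following property. If the graph $\Gamma_\tau=\{x=g(\tau,y)\}$ meets $K^+$,
then $h\le\beta^{1/10}\rho$ on all of $\Gamma_\tau$.
When $\rho\ge\beta^{1/2}$, one has $g(\tau,y)=x_0+\tau$.
\end{prop}

\subsection{The Harnack inequality}
We say that $\bH(t,L)$ holds if
\[
h(u(z))\le L\,h(u(z'))\qquad(|z|,|z'|\le1/2)
\]
for every holomorphic map $u:\D\to U$ with $G(u(0))\ge t$. Recall that $G\circ u$ is
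positive and harmonic, so on $\{|z|\le1/2\}$ it is within a factor $3$ of $G(u(0))$.

\begin{theo}[Harnack inequality]\label{harnack}
There is a universal $L_0$ such that $\bH(t,L_0)$ holds for all $t>0$.
\end{theo}

We shall show that a poor constant improves itself to a universal one. In the next two
lemmas we assume that $\bH(t,L)$ holds with $L\le\beta^{-1/20}$.

\begin{lemma}\label{horiz}
Let $P\in U$ satisfy $G(P)\ge t$, $\delta(P)<1$ and $\delta(P)\le2Bh(P)$. Then
$\rho(P)\le2\delta(P)$.
\end{lemma}

\begin{proof}
Write $P=(x,y)$ and $\delta=\delta(P)$. Let $Q=(x',y')\in K^+$ be at distance $\delta$ from
$P$, and put $Q'=(x',y)$. Then $\|f(Q)-f(Q')\|\le\beta\delta$, so
$h(Q')\le\Lambda\beta\delta$. If $\rho(P)>2\delta$, the horizontal disk of radius $2\delta$
about $P$ lies in $U$. Then $h(P)\le L\Lambda\beta\delta<\delta/2B$, a contradiction.
\end{proof}

\begin{lemma}[Confinement]\label{confine}
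Let $P,\rho,g$ be as in Proposition \ref{curves}, with $|x_0|\le R+1$.
\begin{enumerate}
\item There is $\tau_1$ with $|\tau_1|\le2\rho$ such that $h\le\beta^{1/10}\rho$ on
$\Gamma_{\tau_1}$.
\item Let $u=(x,y):\D\to U$ be holomorphic, with $G(u(0))\ge t$ and
\[
|y(0)|<H,\qquad|x(0)-g(0,y(0))|\le\rho,\qquad h(u(0))\ge\beta^{1/30}\rho .
\]
Then $|y(z)|<H$ and $|x(z)-g(0,y(z))|\le C\rho$ for $|z|\le1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\rho\le3R$. Choose $e_1\in K_{y_0}$ with $|e_1-x_0|=\rho$. By Lemma \ref{up},
choose $e_2\in K_{y_0}$ with $c_0\rho\le|e_2-e_1|\le\rho$. Since
$|\partial_\tau g-1|\le1/10$, there are $\tau_1,\tau_2$ with $g(\tau_i,y_0)=e_i$ and
$|\tau_1|\le2\rho$. The functions $g_i=g(\tau_i,\cdot)$ satisfy $|g_2-g_1|\asymp\rho$ at
all heights. Both graphs meet $K^+$, so $h\le\beta^{1/10}\rho$ on them. This proves (1).

In (2) we have $|x(0)|\le5R$. By \eqref{Gx} and Harnack's inequality for $G$, there is a
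universal $R_1$ with $|x(z)|\le R_1$ for $|z|\le1/2$. We require $H\ge R_1$; then
$|y(z)|<H$ for these $z$. Moreover
\[
h(u(z))\ge L^{-1}\beta^{1/30}\rho>\beta^{1/10}\rho\qquad(|z|\le1/2).
\]
So $u$ avoids both graphs on this disk, and the holomorphic function
\[
\sigma=\frac{x-g_1(y)}{g_2(y)-g_1(y)}
\]
omits $0$ and $1$ on $\{|z|<1/2\}$. Since $|\sigma(0)|\le C$, Schottky's theorem gives
$|\sigma|\le C$ for $|z|\le1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{harnack}]
Where $G\ge1$ we have $c\le h\le1$, by \eqref{hprop}. So $\bH(3,L_0)$ holds if $L_0$ is
large. It suffices to show that $\bH(t,L_0)$ implies $\bH(t/2,L_0)$, for a suitable
universal $L_0$.

Assume $\bH(t,L_0)$. Apply it to $f^6\circ u$ and use
$M^{-1}h\circ f\le h\le\Lambda\,h\circ f$. This gives $\bH(t/64,L)$ with
$L=L_0(\Lambda M)^6\le\beta^{-1/20}$, so the two lemmas are available. We claim that there
is a universal $C_0$, independent of $L_0$, such that
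\begin{equation}\label{claim}
h(u(z))\le C_0\,h(u(0))\qquad\text{if }|z|\le1/4\text{ and }G(u(0))\ge t/6 .
\end{equation}

Choose $l$ with $h(u(0))=\Lambda^l\delta(f^l(u(0)))$. Then $P=f^l(u(0))$ satisfies
$h(P)=\delta(P)$, and $h\circ u\le\Lambda^lh\circ f^l\circ u$. Replacing $u$ by
$f^l\circ u$, we may assume $l=0$. If $h(P)=1$ there is nothing to prove. Otherwise
$\rho:=\rho(P)\le2h(P)$ by Lemma \ref{horiz}, and Lemma \ref{confine} applies.

For $|z|\le1/4$, the point $Q=u(z)$ is therefore at horizontal distance at most $C_1\rho$
from a point $Q^*\in\Gamma_{\tau_1}$ of the same height, with $C_1\ge1$ universal. If
$\rho(Q)\le2C_1\rho$, then $h(Q)\le2C_1\rho$. If not, the horizontal disk of radius
$2C_1\rho$ about $Q$ lies in $U$. Since $G(Q)\ge t/18$, we then get
$h(Q)\le Lh(Q^*)\le\rho$. This proves \eqref{claim} with $C_0=4C_1$.

Now let $G(u(0))\ge t/2$. Applying \eqref{claim} to disks of radius $1/2$ centered in
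$\{|z|\le1/2\}$, we get $h(u(z))\le C_0h(u(z'))$ whenever $|z|,|z'|\le1/2$ and
$|z-z'|\le1/8$. Thus $\bH(t/2,L_0)$ holds provided $L_0\ge C_0^8$.
\end{proof}

In particular, if $u:\D^2\to U$ is holomorphic, then $G$ and $h$ vary by at most a
universal factor on $u(\frac12\overline\D^2)$.

\subsection{Vertical tubes}\label{sec:tubes}

\begin{defin}
A point $P\in U\cap S$ is \emph{good} if $\delta(P)<2Bh(P)$.
\end{defin}

Let $P$ be good, with $|x|\le R+1$. By Lemma \ref{horiz} when $\delta(P)<1$, and trivially
when $\delta(P)=1$,
\begin{equation}\label{rhodelta}
\rho(P)\le3R\,\delta(P).
\end{equation}
So Proposition \ref{curves} applies. Put $g_P=g(0,\cdot)$, $s_P=x-g_P(y)$ and
\begin{align*}
T_P&=\{|s_P|<\rho(P)/4,\ |y|<H\},\\
\tfrac12T_P&=\{|s_P|\le\rho(P)/8,\ |y|\le H/2\}.
\end{align*}
In the coordinates $(s_P,y)$ the tube $T_P$ is a bidisk.

\begin{prop}[Tubes]\label{tubes}
One has $T_P\subset U$. There is a universal $C_2\ge1$ such that every holomorphic map
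$u:\D\to U$ with $u(0)\in\frac12T_P$ satisfies
\[
|s_P(u(z))-s_P(u(0))|\le C_2|z|\,\rho(P)\qquad(|z|\le1/4).
\]
\end{prop}

\begin{proof}
Write $\rho=\rho(P)$. A point of $T_P$ lies on a graph $\Gamma_\tau$ with $|\tau|<\rho/3$.
This graph meets the horizontal line through $P$ within distance $\rho/2$ of $P$. At that
point Theorem \ref{harnack} gives $h\ge\rho/(6RBL_0)>\beta^{1/10}\rho$. So $\Gamma_\tau$
misses $K^+$, and $T_P\subset U$.

It follows that $h\asymp h(P)$ on $\frac12T_P$, hence $h(u(0))\ge\beta^{1/30}\rho$. Now
apply Lemma \ref{confine} and the Schwarz lemma.
\end{proof}

If $|x|\ge R$, then $P$ is good and $g_P$ is constant. When $|x|>R+1$ we take this as a
definition: $g_P\equiv x$ and $T_P=\{|s_P|<1/2,\ |y|<H\}\subset U$.

\emph{We now fix $H=\max(R_1,400\,C_2R)$.}

\section{Flattening along the tubes}\label{sec:flat}

We construct a map that collapses most of the good region onto $\LL$, and we bound its
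effect on small sets. Fix a small $\e>0$. The constants below do not depend on it.

\subsection{The flattening map}
Let $\chi:S\to[0,1]$ be smooth, equal to $1$ on $\{\delta\le Bh,\ G\ge2\e\}$ and supported
in $\{\delta<2Bh,\ G>\e\}$. Take a locally finite smooth partition of unity $(\phi_i)$ on
the set of good points, with $\phi_i$ supported in $T_{P_i}$ and within distance $1/2$ of
a good point $P_i$. If $\phi_i(Q)\ne0$, the graph of
\[
g_{i,Q}=g_{P_i}+s_{P_i}(Q)
\]
passes through $Q$ and lies in $U$. For a good point $Q=(x,y)$ define
\[
\Pi(Q)=\Bigl(\sum_i\phi_i(Q)\,g_{i,Q}(y'),\ y'\Bigr),\qquad y'=(1-\chi(Q))\,y ,
\]
and set $\Pi(Q)=Q$ at the other points of $S$. The map $\Pi:S\to S$ is smooth. It is the
identity where $\chi=0$, in particular on $\{G\le\e\}$. It equals $(x,y)\mapsto(x,0)$ on
$\{|x|\ge R+1\}$.

\begin{lemma}\label{Pi}
\begin{enumerate}
\item If $P$ is good, $|x(P)|\le R+1$ and $Q\in\frac12T_P\cap S$, then
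$|s_P(\Pi(Q))-s_P(Q)|\le\rho(P)/100$.
\item On $U\cap S\cap\{|x|\le R+1\}$ one has $G\circ\Pi\asymp G$, $h\circ\Pi\asymp h$ and
$\delta\circ\Pi\ge\delta/10$.
\item There is a universal $C_3\ge2$ such that the open set
\[
\cF=\{P\in U:\ \delta<(B/C_3)\,h,\ \ G>C_3\e\}
\]
satisfies $\Pi(S)\cap\cF\subset\LL$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $Q$ is good. Parametrize the graph of $g_{i,Q}$ by
$y=y(Q)+zH/2$, $z\in\D$. The height $y'$ corresponds to $|z|\le2R/H$. By
Proposition \ref{tubes}, $s_P$ changes by at most $\rho(P)/100$ between $Q$ and the point
of this graph at height $y'$. As $s_P$ is affine in $x$, the bound passes to convex
combinations.

(2) We may again assume that $Q$ is good. By (1) with $P=Q$, both $Q$ and $\Pi(Q)$ lie in
$\frac12T_Q$, where $G$ and $h$ vary by a universal factor. The ball of radius
$\min(1,\rho(Q)/10)$ about $\Pi(Q)$ lies in $T_Q$, which gives the bound on $\delta$.

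(3) If $\chi(Q)=1$, then $\Pi(Q)\in\LL$. If $\chi(Q)<1$, then $|x(Q)|\le R+1$, and either
$\delta(Q)>Bh(Q)$ or $G(Q)<2\e$. In both cases (2) shows that $\Pi(Q)\notin\cF$ when $C_3$
is large.
\end{proof}

\subsection{Cells}
Let $r_1=1/(400\,C_2)$. A \emph{cell} is a set $u(r_1\overline\D^2)$, where $u:\D^2\to U$
is any holomorphic map. The functions $G$ and $h$ vary by a universal factor on a cell, and
the image of a cell under $f$ is a cell.

Any set $u(\frac12\overline\D^2)$ is covered by $C$ cells. This applies to $\frac12T_P$.
It also applies, with $u$ independent of one variable, to the disk
\[
D_Q=\{(x,0):|x-x(Q)|\le\rho(Q)/2\},\qquad Q\in\LL\cap U .
\]

\begin{lemma}\label{cells}
Let $\cC$ be a cell.
\begin{enumerate}
\item The set $\Pi(\cC\cap S\cap\{|x|\le R+1\})$ is covered by $C$ cells.
\item The integral of $\rho^{-2}$ over $\cC\cap\LL\cap\cF\cap\{|x|\le R\}$ is at most $C$.
\end{enumerate}
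\end{lemma}

\begin{proof}
Any two points of $\cC$ can be written $v(0)$ and $v(4r_1)$, for a holomorphic map
$v:\D\to U$. So if $\cC$ contains a good point $P$ with $|x|\le R+1$,
Proposition \ref{tubes} gives
\[
\cC\subset\{|s_P|\le\rho(P)/100\}.
\]
In (1), if there is no such point, $\Pi$ is the identity on the set considered. If there is
one, the image lies in $\frac12T_P$ by Lemma \ref{Pi}(1). In (2), any point $P$ of the
domain of integration is good, so this domain lies within $\rho(P)/100$ of $P$.
\end{proof}

\section{Filling loops (Theorem \ref{B})}\label{sec:loop}

This section contains our substitute for the maximum principle. A \emph{cycle} is a smooth
singular $1$-cycle. It \emph{bounds} in a set if it is the boundary of an integral current
with compact support in that set.

\begin{theo}[Filling theorem]\label{loop}
There are universal constants $C$ and $\theta<1$ such that the following holds when $|b|$
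is small enough. For every $n\ge1$ there is $\eta>0$ such that, for every cycle $\gamma$ in
$V\cap\{G<\eta\}$, the cycle $f^n(\gamma)$ bounds in $V\cap\{G\le C\theta^n\}$.
\end{theo}

\subsection{The flattened fillings}
Fix $n$. Let $\e$ be small, depending on $n$ and $f$, and put $\eta=d^{-n}\e$. For
$k\le n$ the cycle $f^k(\gamma)$ lies in $V\cap\{G<\e\}$, where $\Pi$ is the identity. Let
$\Delta_0\subset V$ be a cone over $\gamma$, and define
\[
\Delta_k=(\Pi\circ f)_*\Delta_{k-1}\qquad(1\le k\le n).
\]
This makes sense as long as $\supp\Delta_{k-1}\subset V$, and then
$\partial\Delta_k=f^k(\gamma)$.

In the open set $\cF$, the current $\Delta_k$ has no boundary and is supported in $\LL$,
by Lemma \ref{Pi}(3). By the constancy theorem \cite[4.1.31]{Fe}, it has constant
multiplicity on each component of $\LL\cap\cF$. Hence
\[
\cO_k:=\supp\Delta_k\cap\cF\quad\text{is a union of components of }\LL\cap\cF .
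\]
We take $B>C_3$, so that $\cF\supset S\cap\{|x|\ge R\}$. The component containing
$\LL\cap\{|x|\ge R\}$ is unbounded, so it is not part of $\cO_k$. Therefore
$\supp\Delta_k\subset V\cap\{|x|<R\}$, and the construction continues.

Let $q\in(0,1]$ be the universal exponent given by Lemma \ref{agmon} below, and let
$B_0=5RL_0$. On $\LL\cap U$ put $w=G^2h^{2q}\rho^{-2}$, and define
\[
I_k=\int_{\cO_k}w,\qquad E_k=\int_{\cO_k\cap\{\rho\le B_0h,\ G\ge4C_3\e\}}w .
\]

\subsection{Two inequalities}

\begin{lemma}[Weighted maximum principle]\label{agmon}
There is a universal $q\in(0,1]$ such that $E_k\le C(\log B)^{-2}I_k$ whenever $B$ is
larger than a universal constant.
\end{lemma}

\begin{proof}
By Theorem \ref{harnack}, $h$ varies by a universal factor on each disk $D_Q$. A Whitney
partition of unity then gives a smooth function $\tilde h\asymp h$ on $\LL\cap U$ with
$|\nabla\log\tilde h|\le C/\rho$.

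Let $\psi=1$ where $\rho/\tilde h\le B^{1/4}$, let $\psi=0$ where
$\rho/\tilde h\ge B^{1/2}$, and let $\psi$ be affine in $\log(\rho/\tilde h)$ in between.
Then $|\nabla\psi|\le C/(\rho\log B)$. Put $\tilde G=(G-2C_3\e)_+$. For large $B$ we have
$\psi=1$ on $\{\rho\le B_0h\}$, and the support of $\psi\tilde G$ lies in $\cF$.

Set $\phi=\tilde h^q\psi$ on $\cO_k$ and $\phi=0$ elsewhere. Since $\cO_k$ is a bounded
union of components of $\LL\cap\cF$, the function $\phi\tilde G$ is Lipschitz with compact
support in $\cO_k$. As $G$ is harmonic there, $\int\nabla G\cdot\nabla(\phi^2\tilde G)=0$.
Hence $\int|\nabla(\phi\tilde G)|^2=\int\tilde G^2|\nabla\phi|^2$, and \eqref{hardy} gives
\[
\int\frac{\phi^2\tilde G^2}{\rho^2}\le C\int\tilde G^2|\nabla\phi|^2
\le Cq^2\int\frac{\phi^2\tilde G^2}{\rho^2}+\frac{C}{(\log B)^2}\,I_k .
\]
These constants do not depend on $q\in(0,1]$. Choose $q$ with $Cq^2\le1/2$ and absorb the
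first term on the right. The left side is at least $cE_k$.
\end{proof}

For the second inequality we trace the points of $\supp\Delta_k$ backwards. Let
\[
X_m=\{Q\in\cO_m:\ h(Q)=\delta(Q),\ G(Q)\ge12C_3\e\}.
\]
If $Q\in X_m$, then $\rho(Q)\le3Rh(Q)$ by \eqref{rhodelta}. So $\rho\le B_0h$ and
$G\ge4C_3\e$ on $D_Q$. We take $B>C_3B_0$. Then $D_Q\subset\cF$, and $D_Q\subset\cO_m$ by
connectedness. Thus $D_Q$ lies in the domain of integration of $E_m$, and
\begin{equation}\label{disk}
\sup_{D_Q}G^2h^{2q}\le C\int_{D_Q}w\le CE_m .
\end{equation}

Let $P\in\supp\Delta_k\cap U$. Since $\supp\Delta_m\subset\Pi(f(\supp\Delta_{m-1}))$, there
is a \emph{chain} $Q_0=P,Q_1,\dots,Q_k$ in $V\cap U$ with
\[
Q_i\in\supp\Delta_{k-i},\qquad Q_{i-1}=\Pi(f(Q_i)).
\]
Each $f(Q_i)$ has $|x|\le R+1$, because its image under $\Pi$ lies in $V$. By
Lemma \ref{Pi}(2), there is a universal $C_4\ge1$ with
\[
G(Q_{i-1})\le C_4G(Q_i),\qquad h(Q_{i-1})\le C_4h(f(Q_i)).
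\]
Let $j$ be the least index with $1\le j<k$ and $h(Q_j)=\delta(Q_j)$, and put $j=k$ if there
is none. By \eqref{hprop}, $h(f(Q_i))=h(Q_i)/\Lambda$ for $1\le i<j$, and
$h(f(Q_j))\le Mh(Q_j)$. Therefore
\begin{equation}\label{chain}
G(P)\le C^jG(Q_j),\qquad h(P)\le C^j\Lambda^{1-j}h(Q_j).
\end{equation}
Put $\e_*=12C_3C_4^n\e$. If $G(P)\ge\e_*$ and $j<k$, then $Q_j\in\cF$, and so
$Q_j\in X_{k-j}$.

\begin{lemma}\label{back}
If $\e$ is small enough, then for $1\le k\le n$ and a universal $C_5$,
\[
I_k\le\sum_{j=1}^{k-1}C_5^j\Lambda^{2q(1-j)}E_{k-j}+C_5^k\Lambda^{2q(1-k)}+4^{-n}.
\]
\end{lemma}

\begin{proof}
By \eqref{finite}, the points with $G<\e_*$ contribute at most $4^{-n}$ to $I_k$ when $\e$
is small. Choose a chain for each other point $P\in\cO_k$. The points with $j=k$ lie in
$\{h\le C^k\Lambda^{1-k}\}$, so by \eqref{finite} they contribute at most
$C^k\Lambda^{2q(1-k)}$.

Now fix $j<k$. By the Besicovitch theorem, $X_{k-j}$ is covered by disks $D_Q$, with
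$Q\in X_{k-j}$, of universally bounded overlap. Fix one of them and consider the points $P$
with index $j$ and $Q_j\in D_Q$. Applying Lemma \ref{cells}(1) $j$ times, we cover these
points by $C^j$ cells, each containing one of them. By \eqref{chain} and \eqref{disk}, on
each of these cells
\[
G^2h^{2q}\le C^j\Lambda^{2q(1-j)}\int_{D_Q}w .
\]
By Lemma \ref{cells}(2), the integral of $w$ over the part of $\cO_k$ covered by the cells
obeys a bound of the same form. Summing over the disks gives
$C^j\Lambda^{2q(1-j)}E_{k-j}$.
\end{proof}

\subsection{Proof of Theorem \ref{loop}}\label{sec:end}
Enlarge $C_5$ so that, by \eqref{chain},
\begin{equation}\label{chain2}
G(P)^2h(P)^{2q}\le C_5^j\Lambda^{2q(1-j)}\,G(Q_j)^2h(Q_j)^{2q}.
\end{equation}
\emph{Fix $\Lambda$} with $C_5\Lambda^{-2q}\le1/4$. Then
$C_5^j\Lambda^{2q(1-j)}\le4C_5\,4^{-j}$ for all $j\ge1$. Next \emph{fix $B$} so large that
Lemmas \ref{agmon} and \ref{back} give
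\[
E_k\le\frac12\Bigl(\sum_{j=1}^{k-1}4^{-j}E_{k-j}+4^{-k}\Bigr)\qquad(1\le k\le n).
\]
All parameters now have universal values, so the smallness condition on $|b|$ is
universal. By induction, $E_k\le2^{-k}$.

Let $P\in\supp\Delta_n$ with $G(P)\ge\e_*$, and choose a chain for $P$. If $j<n$, then
\eqref{chain2} and \eqref{disk} give $G(P)^2h(P)^{2q}\le C4^{-j}E_{n-j}\le C2^{-n}$. If
$j=n$, the same bound follows from \eqref{chain2}, since $G\le C$ and $h\le1$ on $V$. As
$G\le Ch^\kappa$ on $V$, we conclude that
\[
G(P)\le C\theta^n,\qquad\theta=2^{-\kappa/(2\kappa+2q)} .
\]
We may take $\e$ so small that $\e_*\le\theta^n$. Then $\Delta_n$ is supported in
$V\cap\{G\le C\theta^n\}$ and has boundary $f^n(\gamma)$. \qed

\subsection{Proof of Theorem \ref{B}}
A continuous function $K\to\C^*$ differs by a factor with a continuous logarithm from a
smooth nonvanishing function $F$ defined on a neighborhood $\cN$ of $K$. The compact sets
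$f^m(V\cap K^+)$ decrease to $K$. So there are $m$ and $t>0$ with
$f^m(V\cap\{G\le t\})\subset\cN$.

Choose $n$ with $C\theta^n\le t$, and take $\eta\le d^{-n}t$ as in Theorem \ref{loop}. Then
\[
\cN'=f^{m+n}\bigl(\inte V\cap\{G<\eta\}\bigr)\subset\cN
\]
is an open neighborhood of $K$, and every cycle in $\cN'$ bounds in $\cN$. The closed form
$dF/F$ thus has no periods in $\cN'$, and $F$ has a logarithm there. \qed

\section{Non-existence of Herman rings (Theorems \ref{A} and A$'$)}\label{sec:herman}

We assume that $|b|$ is small enough for Theorem \ref{loop} and that $\beta<d^{-2}$.

\subsection{Periods of an invariant curve}

\begin{prop}\label{periods}
Let $\gamma\subset\inte K^+$ be a smooth oriented closed curve that is preserved, with its
orientation, by $f^N$. Then $\int_\gamma\alpha=0$ for every holomorphic $1$-form $\alpha$
with polynomial coefficients.
\end{prop}

\begin{proof}
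In this proof the constants may depend on $f$, $\gamma$ and $\alpha$, but not on $n$. Up to
an exact form, $\alpha=F\,dx$ with $F$ a polynomial. Note that $\gamma\subset K$.

\smallskip\noindent
(1) \emph{An integral formula.} Let $\Delta$ be a cone over $\gamma$ with vertex $0$. Take
a smooth radial probability density on a ball about $0$ so small that
$\gamma+v\subset K^+$ and $\Delta+v\subset V$ for all $v$ in the ball. The average of the
currents $\Delta+v$ is a smooth $2$-form $\Theta$ supported in $V$. Let $\chi_0(x)$ be
smooth, equal to $1$ for $|x|\le R-2$ and to $0$ for $|x|\ge R-1$.

Let $n$ be a multiple of $N$. The function $v\mapsto\int_{\gamma+v}(f^n)^*\alpha$ is
holomorphic and equals $\int_\gamma\alpha$ at $v=0$. On $\gamma+v$ we have
$\chi_0(x_n)=1$. By the mean value property and Stokes' theorem,
\[
\int_\gamma\alpha=\int\Theta\wedge(f^n)^*\bigl(\chi_0\,\partial_yF\,dy\wedge dx\bigr)
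+\int\Theta\wedge(f^n)^*\bigl(F\,\partial_{\bar x}\chi_0\,d\bar x\wedge dx\bigr).
\]
If $P\in V$ and $|x_n|\le R$, then $f^n(P)\in V$. So the first term is $O(\beta^n)$. For
$R-2\le|\xi|\le R-1$, consider the smooth curve
\[
Z_\xi=\{x_n=\xi\}\cap\{|y|<R+1\}\subset\{|x|<R\}.
\]
Slicing the second term by $x_n$, we obtain
\begin{equation}\label{slice}
\Bigl|\int_\gamma\alpha\Bigr|\le C\beta^n+
C\int_{R-2\le|\xi|\le R-1}\Bigl|\int_{Z_\xi}(F\circ f^n)\,\Theta\Bigr|\,dA(\xi).
\end{equation}

\smallskip\noindent
(2) \emph{The linking numbers vanish.} Let $Z$ be a component of $Z_\xi$. It is a closed
submanifold of the convex set $\{|y|<R+1\}$, and $G\ge cd^{-n}$ on $Z$ by \eqref{Gx}. The
integral $\int_Z\Theta$ is the average of the linking numbers of $Z$ with the curves
$\gamma+v$. These are all equal, since $\gamma+v\subset K^+$. Apply Theorem \ref{loop} with
a very large multiple of $N$: the curve $\gamma$ bounds in $V\cap\{G<cd^{-n}\}$, which is
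disjoint from $Z$. Hence $\int_Z\Theta=0$.

We may therefore subtract a constant from $F\circ f^n$ on each component. Let $D(\xi)$ be
the largest diameter of a component of $f^n(Z_\xi)$. The curve $\{x_n=\xi\}$ has degree
$d^n$, so $Z_\xi$ has area at most $Cd^n$. Thus the inner integral in \eqref{slice} is at
most $Cd^nD(\xi)$.

\smallskip\noindent
(3) \emph{The components are small.} Let $Y(w)$ be the second coordinate of
$f^{-n}(\xi,w)$. It is a polynomial of degree $d^n$, and
$f^n(Z_\xi)=\{\xi\}\times\{|Y|<R+1\}$. Let $a(\xi)$ be the area of $\{|Y|<R+2\}$. By the
coarea formula and the Cauchy--Schwarz inequality, for some $r\in(R+1,R+2)$ the curve
$\{|Y|=r\}$ has length at most
\[
\int_{\{|Y|<R+2\}}|Y'|\le C\bigl(d^na(\xi)\bigr)^{1/2}.
\]
This length bounds $D(\xi)$. The sets $\{\xi\}\times\{|Y|<R+2\}$ lie in the image under
$f^n$ of the bidisk $\{|x|<R,\ |y|<R+2\}$. That image has volume $C\beta^{2n}$. So
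$\int a(\xi)\,dA\le C\beta^{2n}$, and $\int D(\xi)\,dA\le Cd^{n/2}\beta^n$.

Inserting this in \eqref{slice} gives $|\int_\gamma\alpha|\le C(d^{3/2}\beta)^n$, which
tends to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Suppose that $\cA$ is a Herman ring of period $N$, with basin $\Omega$ and retraction
$\pi:\Omega\to\cA$. Let $z$ be a coordinate on $\cA$ in which $f^N$ is a rotation, and let
$\gamma$ be a circle $\{|z|=r\}$. The form $\pi^*(dz/z)$ is holomorphic on $\Omega$. Extend
it by zero to the other components of $\inte K^+$. Its integral over $\gamma$ is $2\pi i$.

The polynomial hull $\hat\gamma$ lies in $\inte K^+$. Indeed, for small $v$ the
plurisubharmonic function $G$ vanishes on $\gamma+v$, hence on its hull $\hat\gamma+v$. By
the Oka--Weil theorem, the coefficients of our form are uniform limits of polynomials on
$\hat\gamma$. Proposition \ref{periods} then shows that its integral over $\gamma$ is zero,
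a contradiction. \qed

\subsection{Proof of Theorem A$'$}
For $|c|\le16$ apply Theorem \ref{A}. Let $|c|>16$ and $|b|\le1$, and put $m=\max_K|x|$.
The relation $x^2=x_1+by-c$ gives $m\le1+\sqrt{1+|c|}$, and then $|x|^2\ge|c|-2m\ge4$ on
$K$. So $|p'|\ge4$ on $K$, and $\|Df^n\|\ge3^n$ there. The derivatives $Df^n$ are locally
bounded on $\inte K^+$. Hence $K\cap\inte K^+$ is empty, and there is no Herman ring. \qed

\appendix
\section{Stable curves of finite order}\label{app}

We prove Proposition \ref{curves}. It is a holomorphic version of a construction from
\cite{BC}. Here $C_*$ denotes constants that may also depend on $H$, $\Lambda$ and $B$.

If $\rho\ge\beta^{1/2}$, take $g=x_0+\tau$. Then $f(\Gamma_\tau)$ has diameter at most
$2\beta H$. So if $\Gamma_\tau$ meets $K^+$, then
$h\le2\Lambda\beta H\le\beta^{1/10}\rho$ on it.

From now on let $\rho<\beta^{1/2}$, and define $l\ge2$ by
$\beta^{l/2}\le\rho<\beta^{(l-1)/2}$. Then $\rho\le\beta^{l/4}$.

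\subsection{A lower bound for the derivative}
Let $(x_j)$ be the orbit of $P$. Put $a_j=p'(x_j)$, $D_j=\partial x_j/\partial x_0$ and
$\vec D_j=(D_j,D_{j-1})$, so that $\vec D_0=(1,0)$. Let $Q=(e,y_0)\in K^+$ with
$|e-x_0|=\rho$. By induction on $j\le l$,
\[
\|f^j(Q)-f^j(P)\|\le M^j\rho\le1,\qquad
\|f^j(Q)-f^j(P)-(e-x_0)\vec D_j\|\le M^{2j}\rho^2 .
\]
In particular $|x_j|\le R-1$ for $0\le j\le l$. On the other hand,
\[
\|f^j(Q)-f^j(P)\|\ge\delta(f^j(P))\ge\Lambda^{-j}h(P)\ge\Lambda^{-j}\rho/(6RB).
\]
With $\mu=1/(12RB\Lambda)$, the Euclidean norm of $\vec D_j$ therefore satisfies
\begin{equation}\label{pliss}
\mu^j\le|\vec D_j|\le(2M)^j\qquad(0\le j\le l).
\end{equation}

\subsection{The linear problem}
For $v=(v_j)_{0\le j<l}$ and $s>0$, put $\|v\|_s=\max_j|v_j|s^{-j-1}$. Given
$\eta=(\eta_j)_{0\le j<l}$, consider the problem
\[
v_{j+1}=a_jv_j-bv_{j-1}+\eta_j\quad(0\le j<l),\qquad v_{-1}=0,\qquad\vec v_l\perp\vec D_l,
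\]
where $\vec v_j=(v_j,v_{j-1})$. It has a unique solution, and we set
$\cK\eta=(v_j)_{0\le j<l}$. We claim that, for a suitable $C_*$,
\begin{equation}\label{lin}
|(\cK\eta)_j|\le(C_*s)^{j+1}\|\eta\|_s\qquad\text{whenever }\beta\le s\le1/C_* .
\end{equation}

Assume $\|\eta\|_s\le1$. Write $\vec v_j=r_j\vec D_j+\vec u_j$ with
$\vec u_j\perp\vec D_j$, and let $w_j=\det(\vec D_j,\vec v_j)$. Then $w_0=0$ and
$w_{j+1}=bw_j-D_j\eta_j$, so $|w_j|\le(2Ms)^j$. By \eqref{pliss},
\[
|\vec u_j|=|w_j|/|\vec D_j|\le(2Ms/\mu)^j .
\]
Next, for $1\le j<l$,
\[
|r_{j+1}-r_j|\le\frac{2M|\vec u_j|+|\eta_j|}{|\vec D_{j+1}|}\le(C_*s)^j .
\]
Since $r_l=0$, summation gives $|r_j|\le2(C_*s)^j$. After enlarging $C_*$ we get
$|\vec v_j|\le(C_*s)^j$ for $1\le j\le l$. As $v_j$ is a component of $\vec v_{j+1}$, this
proves \eqref{lin}.

\subsection{The nonlinear problem}
Let $N(v)_j=p(x_j+v_j)-p(x_j)-a_jv_j$. Put $D=(D_j)_{0\le j<l}$ and
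$\mathbf e=(1,0,\dots,0)$. For $|\tau|<4\rho$ and $|y|<H$, consider the equation
\begin{equation}\label{fix}
v=\tau D+\cK\bigl(N(v)-b(y-y_0)\mathbf e\bigr).
\end{equation}
If $v$ is a solution, the orbit of $(x_0+v_0,y)$ has first coordinates $x_j+v_j$ for
$0\le j<l$.

Let $s_1=\beta^{1/5}$. On the ball $\|v\|_{s_1}\le1$ we have
$|N(v)_j-N(v')_j|\le Ms_1^{j+1}|v_j-v'_j|$. Apply \eqref{lin} with $s_1s$ in place of $s$.
It shows that $\cK\circ N$ is Lipschitz on this ball, with constant $MC_*s_1\le1/3$, for
each of the norms $\|\cdot\|_s$ with $\beta^{4/5}\le s\le2M$. Moreover,
\[
\|\tau D\|_{s_1}\le4(M\beta^{1/20})^l\le\tfrac13,\qquad
\|b\,\cK\mathbf e\|_s\le C_*\beta/s\quad(s\ge\beta^{4/5}).
\]
So the right side of \eqref{fix} is a contraction of the ball. Its fixed point $v(\tau,y)$
is holomorphic in $(\tau,y)$ and vanishes at $(0,y_0)$. We set $g=x_0+v_0$.

Differentiate \eqref{fix} in $\tau$ and use the norm with $s=2M$. This gives
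$|\partial_\tau g-1|\le2MC_*s_1\le1/10$. Differentiate it in $y$ and use the norm with
$s=\beta^{4/5}$. This gives
\[
|\partial_yv_j|\le\beta^{4(j+1)/5}\qquad(0\le j<l),
\]
and in particular $|\partial_yg|\le1/(2H)$. One more step of the dynamics shows that
$f^l(\Gamma_\tau)$ has diameter at most $4HM\beta^{4l/5}$. If $\Gamma_\tau$ meets $K^+$,
then on $\Gamma_\tau$
\[
h\le4HM\Lambda^l\beta^{4l/5}\le\beta^{1/10}\beta^{l/2}\le\beta^{1/10}\rho .
\]
This completes the proof of Proposition \ref{curves}. \qed

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order
elliptic equations}, Math. Notes 29, Princeton Univ. Press, 1982.

\bibitem{An} A. Ancona, \emph{On strong barriers and an inequality of Hardy for domains in
$\mathbb R^n$}, J. London Math. Soc. (2) 34 (1986), 274--290.

\bibitem{BS1} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$:
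currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991), 69--99.

\bibitem{BS2} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. II:
Stable manifolds and recurrence}, J. Amer. Math. Soc. 4 (1991), 657--679.

\bibitem{BC} M. Benedicks and L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of
Math. 133 (1991), 73--169.

\bibitem{BB} P. Berger and S. Biebler, \emph{Emergence of wandering stable components},
J. Amer. Math. Soc. 36 (2023), 397--482.

\bibitem{CP} S. Crovisier and E. Pujals, \emph{Strongly dissipative surface
diffeomorphisms}, Comment. Math. Helv. 93 (2018), 377--400.

\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FS} J. E. Forn\ae ss and N. Sibony, \emph{Complex H\'enon mappings in $\C^2$ and
Fatou--Bieberbach domains}, Duke Math. J. 65 (1992), 345--380.

\bibitem{GY} N. Goncharuk and M. Yampolsky, \emph{Rotation domains for maps of bounded
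type}, arXiv:2605.20376.

\bibitem{HO} J. H. Hubbard and R. W. Oberste-Vorth, \emph{H\'enon mappings in the complex
domain II: projective and inductive limits of polynomials}, in Real and complex dynamical
systems, Kluwer, 1995, 89--132.

\bibitem{Kr} R. Krikorian, \emph{Existence of exotic rotation domains and Herman rings for
quadratic H\'enon maps}, arXiv:2511.01044.

\bibitem{LP1} M. Lyubich and H. Peters, \emph{Classification of invariant Fatou components
for dissipative H\'enon maps}, Geom. Funct. Anal. 24 (2014), 887--915.

\bibitem{LP2} M. Lyubich and H. Peters, \emph{Structure of partially hyperbolic H\'enon
maps}, J. Eur. Math. Soc. 23 (2021), 3075--3128.

\bibitem{Po} Ch. Pommerenke, \emph{Uniformly perfect sets and the Poincar\'e metric}, Arch.
Math. 32 (1979), 192--199.

\bibitem{We} J. Wermer, \emph{The hull of a curve in $\C^n$}, Ann. of Math. 68 (1958),
550--561.

\bibitem{Ya} M. Yampolsky, \emph{KAM-renormalization and Herman rings for 2D maps}, C. R.
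Math. Rep. Acad. Sci. Canada 43 (2021), 78--86.

\end{thebibliography}

\end{document}
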